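\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\Aff{\mathbb{A}}
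\def\E{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\g{\mathfrak{g}}
\def\hg{\widehat{\mathfrak{g}}}

\begin{document}

\title[Direct sums and monodromy of Fourier transforms]{Direct sum decomposability of polynomials and monodromy of their Fourier transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every polynomial $f$ of degree $d+1\geq 3$ in $n$ variables with smooth leading form, we determine, up to scalars, the differential Galois group of the Fourier transform of $e^f$. Its simple factors correspond to the indecomposable direct summands of $f$. If $f$ is not a direct sum, the group is the full special linear, symplectic or special orthogonal group of a space of dimension $d^n$. There is exactly one family of exceptions. It consists of quintics in two variables, contains the equation of the five sides of a regular pentagon, and has group $\Spin_{10}$.

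The same classification holds for the monodromy of the exponential sums with phase $f(x)-y\cdot x$ in all characteristics that are large in terms of $n$ and $d$, and it gives their Sato--Tate laws.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial $f$ is a \emph{direct sum} if some linear change of variables brings it to the shape
\begin{equation}\label{E:ds}
f=f_1(x_1,\dots,x_a)+f_2(x_{a+1},\dots,x_n),\qquad 1\leq a\leq n-1.
\end{equation}
For forms, this property can be studied through the apolar ideal \cite{BBKT}. Fedorchuk \cite{Fed} proved that a smooth form is a direct sum exactly when its associated form, the Macaulay inverse system of its Milnor algebra, is a product of forms in disjoint variables.

The Fourier transform of $f$ also factors when \eqref{E:ds} holds. By this we mean the family of integrals, or of exponential sums,
\begin{equation}\label{E:transforms}
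\int e^{f(x)-y\cdot x}\,dx,
\qquad
S_f(y)=q^{-n/2}\sum_{x\in\FF_q^n}\psi\bigl(f(x)-y\cdot x\bigr),
\end{equation}
regarded as functions of $y$. The algebraic relations among the integrals are governed by a differential Galois group $G_f$, and the distribution of the sums by a monodromy group. Does a factorization of these groups force $f$ to be a direct sum? Can anything else make them small? For instance, for which integers $t$ does
\[
f=x_1^5+x_2^5+5x_1^2x_2^2+t\,x_1x_2
\]
have sums $S_f(y)$ with an atypical distribution? (Example \ref{X:intro} settles this.)

We answer these questions for all \emph{Deligne polynomials}, that is, polynomials whose leading form is smooth. No genericity is assumed. Write $G_f'$ for the derived group of $G_f$. The two groups differ at most by scalars.

\begin{theorema}[see Theorems \ref{T:direct-sum}, \ref{T:groups} and \ref{T:pentagon}]\label{TA}
Let $f\in\CC[x_1,\dots,x_n]$ be a Deligne polynomial of degree $d+1\geq3$. Then $G_f'$ is almost simple if and only if $f$ is not a direct sum. In that case $G'_f\subset\GL_{d^n}$ is
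\[
\begin{cases}
\Symp_{d^n} & \text{if $f$ is antisymmetric and $n$ is odd,}\\
\SO_{d^n} & \text{if $f$ is antisymmetric and $n$ is even,}\\
\Spin_{10}\subset\GL_{16} & \text{if $f$ is pentagonal,}\\
\SL_{d^n} & \text{in all other cases.}
\end{cases}
\]
The group of a direct sum is the tensor product of the groups of its summands.
\end{theorema}

Antisymmetric polynomials are those that are odd up to a translation and a constant. Pentagonal polynomials form the explicit family \eqref{E:pentagon} of quintics in two variables. In particular, among smooth \emph{forms} of given degree in $n$ variables, the group is the same at all points outside the locus of direct sums, however special the form may be in other respects.

\begin{theorema}[see Theorem \ref{T:finite} and Corollary \ref{C:sato-tate}]\label{TB}
In every characteristic larger than a bound depending only on $n$ and $d$, Theorem \ref{TA} also describes the identity component of the geometric monodromy group of the sums $S_f(y)$.
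\end{theorema}

The classification also yields a topological criterion (Corollary \ref{C:betti}). A smooth complex form $f$ of degree at least $3$ is a direct sum if and only if the hypersurface
\[
f(u)+f(v)-f(w)-f(u+v-w)=1
\]
in $\CC^{3n}$ has Betti number $b_{2n-1}\geq4$.

For $n=1$ both theorems are due to Katz \cite{KatzInv,KatzDuke}, with an explicit bound on the characteristic; small characteristics are treated by \v{S}uch \cite{Such}. In several variables, Katz \cite{MMP} computed the monodromy of much larger families of Deligne polynomials, in which terms of degree up to at least three vary. His method derives the fourth moment from the fact that the varying functions take independent values at any four points. Linear functions do not, and direct sums show that the fourth moment then really depends on $f$. See \cite{KT} for moment computations in sparse families in one variable, and \cite{FFK} for the general theory of equidistribution of Fourier transforms. We know of no earlier determination of the groups of \eqref{E:transforms} for all Deligne polynomials in $n\geq2$ variables.

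Our proof goes through the Milnor algebra $M$ of the leading form. In Section \ref{S:milnor} we show that the Lie algebra of $G_f'$ acts on $M$ by a minuscule representation and contains the multiplications by linear forms. Section \ref{S:direct} converts a splitting of this Lie algebra into a splitting of $f$. Section \ref{S:groups} lists the simple Lie algebras that can act on $M$ in this way, and Section \ref{S:pentagon} analyzes the one non-classical entry of the list. Section \ref{S:finite} passes to finite fields.

Several ideas are borrowed. That an irreducible characteristic variety forces a minuscule representation is a principle of Kr\"amer \cite{Kramer} for abelian varieties, where Lawrence and Sawin \cite{LS} prove a classification of similar shape. The degeneration in Proposition \ref{P:normal} is the usual one from a connection to a Higgs field \cite{Simpson}. Weight polytopes of minuscule representations occur as critical sets of deformed weighted homogeneous potentials in work of Lerche and Warner \cite{LW}. The comparison of differential Galois groups with monodromy groups in large characteristic goes back to Katz \cite[Chapter 14]{ESDE}; we prove the version that we need. Our bound on the characteristic is not explicit.

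\subsection{Notation and conventions}
We fix $n\geq1$ and $d\geq2$, and put $\mu=d^n$ and $\sigma=n(d-1)$. Until Section \ref{S:finite} the ground field is $\CC$. We grade
\[
S=\CC[x_1,\dots,x_n],\qquad R=\CC[y_1,\dots,y_n]
\]
by $\deg x_i=1$ and $\deg y_i=d$, and write $\partial_i=\partial/\partial x_i$. The letter $f$ denotes a Deligne polynomial of degree $d+1$, and $F$ its leading form. Thus $\partial_1F,\dots,\partial_nF$ is a regular sequence. It generates the Jacobian ideal $J_F$, and the Milnor algebra $M=S/J_F$ has Hilbert series
\begin{equation}\label{E:hilbert}
(1+t+\dots+t^{d-1})^n.
\end{equation}
So $M$ has dimension $\mu$ and socle degree $\sigma\geq n$. We let $h\in\End M$ act on $M_j$ as multiplication by $j$.

For $\eta\in\CC^n$ let $Z_\eta$ be the scheme $\{\partial_iF=\eta_i \text{ for all } i\}$, which has length $\mu$. The set $\Omega$ of those $\eta$ for which $Z_\eta$ is reduced is Zariski open and dense.

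\subsection{Antisymmetric and pentagonal polynomials}
We call $f$ \emph{antisymmetric} if $f(x)+f(c-x)$ is constant for some point $c$. This forces $d$ to be even.

We call $f$ \emph{pentagonal} if $n=2$ and, after an affine change of variables and the addition of terms of degree at most one, $f$ equals
\begin{equation}\label{E:pentagon}
P_{a,b,c}=x_1^5+x_2^5+10ax_1^3+10bx_2^3+5c(x_1^2+3a)(x_2^2+3b)-5c^3x_1x_2
\end{equation}
with $c\neq0$. The name comes from the identity
$P_{0,0,c}+c^5=\prod_{\zeta^5=1}(\zeta x_1+\zeta^{-1}x_2+c)$.

\subsection{Airy connections}\label{S:airy}
By a connection we mean an algebraic vector bundle with a flat connection on $\Aff^n=\operatorname{Spec}R$. We write $\nabla_i$ for the covariant derivative along $\partial/\partial y_i$.

The \emph{Airy connection} $\E_f$ is the Fourier transform of $Se^f$. Explicitly, it is the vector space $S$ with the operators
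\[
y_i\cdot a=\partial_ia+(\partial_if)\,a,\qquad \nabla_ia=-x_ia .
\]
Lemma \ref{L:basic} shows that this is an irreducible connection of rank $\mu$. The integrals in \eqref{E:transforms} give its solutions.

The differential Galois group $G_f$ is the Tannakian group of $\E_f$. It acts on a fiber. Invariant tensors correspond to horizontal sections, and invariant subspaces of tensor spaces correspond to subconnections. The group is connected because $\Aff^n$ has no non-trivial connected finite \'etale covers. Since it acts irreducibly, $G_f'$ is semisimple and irreducible, and $G_f$ is $G_f'$ or $\CC^*\cdot G'_f$.

Let $\g$ be the Lie algebra of $G'_f$, and let $\hg=\g\oplus\CC\cdot\mathrm{id}$. The projection onto $\hg$ that is orthogonal for the trace form is $G_f$-invariant. It therefore defines a horizontal section
\[
\pi\in\End(\End\E_f).
\]
By parallel transport, all values of $\pi$ are conjugate. Derivations of $\g$ are inner, so Schur's lemma gives, for an endomorphism $X$ of the fiber,
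\begin{equation}\label{E:normalizer}
[\operatorname{ad}X,\pi]=0\quad\Longleftrightarrow\quad X\in\hg .
\end{equation}

\section{First properties of Airy connections}\label{S:milnor}

Choose forms $e_1,\dots,e_\mu\in S$ that map to a basis of $M$.

\begin{lemma}\label{L:basic}
\begin{enumerate}
\item The $e_b$ form an $R$-basis of $\E_f$, and the polynomial $\sum r_b\cdot e_b\in S$ has degree $\max(\deg r_b+\deg e_b)$.
\item $\E_f$ is irreducible, and $\E_f\simeq\E_g$ if and only if $f-g$ is constant.
\item Adding constants $c_i$ to the operators $\nabla_i$ turns $\E_f$ into $\E_{f(x+c)}$. Adding a linear form to $f$ translates $\E_f$ on $\Aff^n$.
\item The dual of $\E_f$ is $\E_{f^-}$, where $f^-(x)=-f(-x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On leading forms, $y_i$ acts as multiplication by $\partial_iF$. The $e_b$ are a basis of $S$ over $\CC[\partial_1F,\dots,\partial_nF]$, so (1) follows by induction on the degree.

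A subconnection is an ideal of $S$ stable under all $\partial_i$, hence is $0$ or $S$. An isomorphism $\E_f\to\E_g$ is $S$-linear, hence a scalar, and then $\partial_if=\partial_ig$. This proves (2). Part (3) is immediate from the definition.

Over the Weyl algebra in $y$, the module $\E_f$ is resolved by the Koszul complex of the commuting operators $y_i-(\partial_if)(-\partial_y)$. Its dual is therefore presented by their formal adjoints $y_i-(\partial_if)(\partial_y)$. This proves (4).
\end{proof}

In particular, $G_f'$ is unaffected by affine changes of variables and by terms of degree at most one.

We extend the degree in Lemma \ref{L:basic}(1) to tensors, giving $e_b^\vee$ the degree $-\deg e_b$. The associated graded module of $\E_f$ is $S$, with $y_i$ acting as $\partial_iF$. Its fiber at $\eta$ is the ring $\CC[Z_\eta]$, and its fiber at $0$ is $M$. The operator $\nabla_i$ raises degrees by at most one, and its part of degree one is multiplication by $-x_i$.

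Let $\eta\in\Omega$ and $z\in Z_\eta$. For large $t$, the function $f(x)-t^d\eta\cdot x$ has a non-degenerate critical point $tz+O(1)$. Expand the critical value as
\begin{equation}\label{E:phi}
\varphi(t,z)=\sum_{j\leq d+1}\varphi_j(z)\,t^j .
\end{equation}
Each $\varphi_j$ is an element of $\CC[Z_\eta]$.

\begin{lemma}\label{L:horizontal}
A nonzero horizontal section $T$ of $\E_f^{\otimes k}\otimes(\E_f^\vee)^{\otimes k}$ has degree $0$. For $\eta\in\Omega$, the value $\overline T(\eta)$ of its leading part is annihilated by the multiplications by $x_1,\dots,x_n$ and by $\varphi_1,\dots,\varphi_{d+1}$, acting on tensors as derivations.
\end{lemma}

\begin{proof}
Fix $\eta\in\Omega$ and restrict to the ray $y=t^d\eta$. We first construct formal solutions by the saddle point method.

With $x=t\xi$, the phase $f(x)-y\cdot x$ becomes $t^{d+1}\Psi(\xi,1/t)$, where $\Psi$ is a polynomial and $\Psi(\xi,0)=F(\xi)-\eta\cdot\xi$. By the Morse lemma with a parameter, there are coordinates $u$ near $z\in Z_\eta$, holomorphic in $1/t$, in which the phase is $\varphi(t,z)-t^{d+1}\sum u_i^2$. Integrate $a\,e^{f-y\cdot x}dx$ over a small real ball in these coordinates. As $t\to+\infty$, the integral has an asymptotic expansion
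\[
\kappa_z\,e^{\varphi(t,z)}\,t^{-\sigma/2}\,I_z(a),\qquad \kappa_z\in\CC^*,\quad I_z(a)\in\CC(\!(1/t)\!),
\]
where $I_z(a)=t^{\deg a}\bigl(a(z)+O(1/t)\bigr)$ for every form $a$. Integration by parts and differentiation in $t$ produce only boundary terms that are exponentially smaller. Hence $I_z$ is $R$-linear, and $e^{\varphi(t,z)}t^{-\sigma/2}I_z$ is a formal horizontal linear functional on the restriction of $\E_f$.

In the basis $t^{-\deg e_b}e_b$, the matrix of the functionals $I_z$ has entries in $\CC[[1/t]]$. Its constant term $(e_b(z))$ is invertible. So the $I_z$ are a system of coordinates, and $T$ has coordinates $T_{\mathbf z,\mathbf z'}\in\CC(\!(1/t)\!)$ indexed by $\mathbf z,\mathbf z'\in Z_\eta^k$. If $m=\deg T$, then
\[
T_{\mathbf z,\mathbf z'}=t^m\bigl(\overline T(\eta)_{\mathbf z,\mathbf z'}+O(1/t)\bigr).
\]
Horizontality says that
\[
\frac{dT_{\mathbf z,\mathbf z'}}{dt}=-\frac{d\Theta}{dt}\,T_{\mathbf z,\mathbf z'},
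\qquad
\Theta=\sum_{a=1}^k\bigl(\varphi(t,z_a)-\varphi(t,z'_a)\bigr),
\]
because the factors $t^{\pm\sigma/2}$ cancel. If $\overline T(\eta)_{\mathbf z,\mathbf z'}\neq0$, it follows that $-d\Theta/dt=m/t+O(t^{-2})$. The derivative of a Laurent series has no term $1/t$. Thus $m=0$, and $\Theta$ contains no positive power of $t$.

Since $\overline T(\eta)\neq0$ for general $\eta$, we get $\deg T=0$. The vanishing of the coefficient of $t^j$ in $\Theta$ is the assertion about $\varphi_j$. The assertion about $x_i$ is the part of degree one of the equation $\nabla_iT=0$.
\end{proof}

\begin{prop}\label{P:normal}
There is an isomorphism $\E_f\simeq R\otimes M$ that preserves degrees, induces the identity of $M$, and makes $\pi$ constant. Under the resulting embedding $\hg\subset\End M$:
\begin{enumerate}
\item $h\in\hg$;
\item $\nabla_i=\partial/\partial y_i+C_i$, where $C_i\in R\otimes\hg$ has degree at most one;
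\item multiplication by any linear form belongs to $\g$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with the isomorphism given by the $e_b$. By Lemma \ref{L:horizontal}, $\pi=\sum_{j\geq0}\pi^{(j)}(y)$ with $\pi^{(j)}$ homogeneous of degree $-j$. Put $\pi(y,s)=\sum s^j\pi^{(j)}(y)$, where $\deg s=1$. For $s\neq0$, the tensor $\pi(y,s)$ is conjugate to $\pi(s^{-d}y)$ by $s^{-h}$. All these tensors therefore lie in one $\SL(M)$-orbit $O$.

By Kempf's theorem \cite{Kempf}, the stabilizer of a vector with non-closed orbit lies in a proper parabolic subgroup. Here the stabilizer acts irreducibly on $M$, so $O$ is closed. Hence $\pi(y,s)\in O$ for $s=0$ as well. Let $\pi_0=\pi(0,0)$, and identify $\hg$ with its image. Since $\pi_0$ has degree $0$, \eqref{E:normalizer} gives $h\in\hg$.

Choose a graded complement $\mathfrak m$ to $\hg$ in $\End M$. The map $X\mapsto\exp(X)\cdot\pi_0$ identifies the formal neighborhood of $0$ in $\mathfrak m$ with that of $\pi_0$ in $O$, compatibly with the gradings. Thus $\pi(y,s)=\exp X(y,s)\cdot\pi_0$ for a formal series $X$ that has no constant term and is homogeneous of degree $0$. The variables $y_i$ and $s$ have positive degrees. So $X$ is a polynomial whose coefficients strictly lower the grading of $M$. The change of basis $\exp X(y,1)$ is then polynomial, preserves degrees, and makes $\pi$ equal to $\pi_0$.

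Now horizontality of $\pi_0$ and \eqref{E:normalizer} give (2). Taking the part of degree one of $C_i$ and setting $y=0$ shows that multiplication by $x_i$ is in $\hg$. It has trace zero, which gives (3).
\end{proof}

In particular, $\overline\pi(\eta)$ is the projection onto a copy $\hg_\eta\subset\End\CC[Z_\eta]$ of $\hg$. We regard $\CC[Z_\eta]$ as an algebra of operators on itself, and put
\[
\Lambda_\eta=\hg_\eta\cap\CC[Z_\eta].
\]

\begin{prop}\label{P:minuscule}
For $\eta\in\Omega$, the space $\Lambda_\eta$ is a Cartan subalgebra of $\hg_\eta$. It contains $1$, the $x_i$, and the $\varphi_j$ with $j\geq1$. The representation of $\g$ on $M$ is minuscule.
\end{prop}

\begin{proof}
The listed functions are in $\Lambda_\eta$ by Lemma \ref{L:horizontal} and \eqref{E:normalizer}. The $x_i$ are commuting semisimple elements, so they lie in a Cartan subalgebra. Their commutant in $\End\CC[Z_\eta]$ is the commutative algebra $\CC[Z_\eta]$. Hence this Cartan subalgebra is $\Lambda_\eta$.

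The weights are the evaluations $\lambda_z$ at the points $z\in Z_\eta$. Let $p_z$ be the indicator function of $z$. Then $\overline\pi(\eta)p_z$ commutes with $\Lambda_\eta$, so it lies in $\Lambda_\eta$, and it is dual to $\lambda_z$ under the trace form. Therefore
\begin{equation}\label{E:inner}
(\lambda_z,\lambda_{z'})=\bigl(\overline\pi(\eta)p_z\bigr)(z').
\end{equation}
The union of the $Z_\eta$ for $\eta\in\Omega$ is Zariski open in $\CC^n$, hence connected. On it the function $z\mapsto(\lambda_z,\lambda_z)$ is continuous and takes finitely many values, so it is constant. The center of $\hg$ contributes $1/\mu$ to each of these numbers. Thus all weights of $\g$ have the same length. For an irreducible representation, this means that they form one orbit of the Weyl group.
\end{proof}

\section{Direct sums and non-simplicity of the Galois group}\label{S:direct}

\begin{theorem}\label{T:direct-sum}
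A Deligne polynomial $f$ is a direct sum if and only if $\g$ is not simple. If $f=f_1+f_2$ as in \eqref{E:ds}, then $G_f=G_{f_1}\otimes G_{f_2}$.
\end{theorem}

\begin{proof}
If $f=f_1+f_2$, then $f_1$ and $f_2$ are Deligne polynomials of degree $d+1$, and $\E_f=\E_{f_1}\boxtimes\E_{f_2}$. Hence $G_f\subset G_{f_1}\otimes G_{f_2}$. Restriction to the two coordinate subspaces shows that $G_f$ contains both factors.

Conversely, let $\g=\g'\oplus\g''$ with both ideals nonzero. Then $M=V'\otimes V''$ with $\dim V',\dim V''\geq2$. Since $h\in\hg$, both factors are graded. We normalize their lowest degrees to be $0$, so that $V'_0$ and $V''_0$ are lines. By Proposition \ref{P:normal}(2),
\[
\E_f=\E'\otimes_R\E'',\qquad \E'=R\otimes V',\quad\E''=R\otimes V'',
\]
for connections $\E'$ and $\E''$ on which each $\nabla_i$ raises degrees by at most one. We let $x_i$ act on them as $-\nabla_i$. The element $1\in\E_f$ has degree $0$, so $1=v'\otimes v''$ with $v'\in V'_0$ and $v''\in V''_0$.

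We have $S_1=M_1=(V'_1\otimes v'')\oplus(v'\otimes V''_1)$. Choose coordinates $x=(x',x'')$ adapted to this decomposition, with dual coordinates $(y',y'')$. Because $\deg y_i\geq2$, the elements of degree at most one in $\E'$ form the space $V'_0\oplus V'_1$. Hence $x''_jv'\in\CC v'$, and likewise $x'_iv''\in\CC v''$. We may add a constant to $\nabla_i$ on one factor and subtract it on the other. Doing so, we arrange that $x''_jv'=0$ and $x'_iv''=0$. The Leibniz rule then gives
\begin{equation}\label{E:product}
a(x')\,b(x'')=\bigl(a(x')v'\bigr)\otimes\bigl(b(x'')v''\bigr)
\end{equation}
for all polynomials $a$ and $b$. These elements span $\E_f$, and $\E'$ and $\E''$ have rank at least two. So neither group of variables is empty.

Let $N'\subset\E'$ be the common kernel of the $x''_j$, and let $N''\subset\E''$ be the common kernel of the $x'_i$. They are torsion-free modules over $\CC[y']$ and $\CC[y'']$, respectively. Elements of $N'$ that are independent over $\CC[y']$ are independent over $R$: differentiating a non-trivial relation suitably in $y''$ gives a non-trivial relation over $\CC[y']$. The same holds for $N''$. Since $\CC(y')\otimes_\CC\CC(y'')$ embeds in $\CC(y)$, the map $N'\otimes_\CC N''\to\E_f$ is injective.

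By \eqref{E:product}, the subspace $\CC[x']v'\otimes_\CC\CC[x'']v''$ of its source already maps onto $\E_f$. Therefore $N'=\CC[x']v'$. In particular $y'_iv'=a_i(x')v'$ for some polynomial $a_i$, and
\[
\partial f/\partial x'_i=y'_i\cdot1=(y'_iv')\otimes v''=a_i(x').
\]
All mixed partial derivatives of $f$ in $x'$ and $x''$ vanish, so $f$ is a direct sum.
\end{proof}

\begin{remark}
The associated form of $F$ is the map $S_1\to M_\sigma$, $x\mapsto x^\sigma$. By Proposition \ref{P:normal}, it is proportional to a matrix coefficient of $G_f'$ restricted to the subgroup $\exp S_1$. So the factorization in \cite{Fed} is the factorization of a matrix coefficient of a tensor product.
\end{remark}

\section{Galois groups of indecomposable polynomials}\label{S:groups}

\begin{theorem}\label{T:groups}
Suppose that $f$ is not a direct sum.
\begin{enumerate}
\item If $f$ is antisymmetric, then $G_f'=\Symp_\mu$ for odd $n$, and $G_f'=\SO_\mu$ for even $n$.
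\item Otherwise, either $G'_f=\SL_\mu$, or $G'_f=\Spin_{10}$ in a half-spin representation. In the second case $n=2$ and $F=x_1^5+x_2^5$ in suitable coordinates.
\end{enumerate}
\end{theorem}

Neither a half-spin representation of $\mathfrak{so}_{10}$ nor the standard representation of $\mathfrak{sl}_\mu$ with $\mu\geq3$ is self-dual. So the theorem follows from Theorem \ref{T:direct-sum} and the next two statements.

\begin{lemma}\label{L:dual}
The algebra $\g$ preserves a nonzero bilinear form on $M$ if and only if $f$ is antisymmetric. The form is then $(-1)^n$-symmetric.
\end{lemma}

\begin{proof}
Such a form exists if and only if $\E_f^\vee\simeq\E_f\otimes L$ for a connection $L$ of rank one. In that case $L^{\otimes\mu}\simeq(\det\E_f)^{\otimes-2}$. The polynomials $\tr C_i\in R$ have degree at most $1<d$, so they are constant. Hence $L$ has constant coefficients. By Lemma \ref{L:basic}, the condition becomes that $f(x+c)+f(-x)$ is constant for some $c$.

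Let $B$ be an invariant form. Invariance under $S_1\subset\g$ gives $B(a,b)=B\bigl(1,a(-x)b(x)\bigr)$. Invariance under $h-\sigma/2\in\g$ shows that $B(1,\cdot)$ vanishes on $M_j$ for $j\neq\sigma$. So $B$ is $(-1)^\sigma$-symmetric, and $\sigma\equiv n\pmod 2$ because $d$ is even.
\end{proof}

\begin{prop}\label{P:lie}
If $\g$ is simple, then one of the following holds.
\begin{enumerate}
\item $\g$ is $\mathfrak{sl}(M)$, $\mathfrak{sp}(M)$ or $\mathfrak{so}(M)$.
\item $\g=\mathfrak{so}_{10}$, $M$ is a half-spin representation, $n=2$, and $F=x_1^5+x_2^5$ in suitable coordinates.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{P:minuscule} and the classification of minuscule representations \cite[VIII, \S7.3]{Bourbaki}, we must examine the following cases. The last row gives the height of the difference between the highest and the lowest weight.
\[
\renewcommand{\arraystretch}{1.3}
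\begin{array}{c|ccccc}
\g & \mathfrak{sl}_m\ (2\leq k\leq m-2) & \mathfrak{so}_{2m+1}\ (m\geq3) & \mathfrak{so}_{2m}\ (m\geq5) & E_6 & E_7\\ \hline
\mu & \binom mk & 2^m & 2^{m-1} & 27 & 56\\
\text{height} & k(m-k) & \binom{m+1}2 & \binom m2 & 16 & 27
\end{array}
\]

Grade $\g$ by $\operatorname{ad}h$. Choose a Cartan subalgebra containing $h-\sigma/2$, and simple roots of non-negative degree. Then $1\in M$ is a lowest weight vector, and $S_1$ is a commutative subspace of $\g_1$ that maps bijectively to $M_1=\g_1\cdot1$. The space $\g_1$ is a direct sum of \emph{blocks}, one for each simple root $\gamma$ of degree one. The block of $\gamma$ is the sum of the root spaces of degree one whose roots involve $\gamma$.

We have $M=S\cdot1$, and the difference of the extreme weights involves every simple root. Therefore:
\begin{equation}\label{E:blocks}
\text{simple roots have degree $0$ or $1$, and $S_1$ projects non-trivially to every block.}
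\end{equation}

If $n=1$, every $M_j$ with $0\leq j\leq\sigma$ is a line. Then no root has degree $0$, and the height equals $\sigma=\mu-1$. This fails for every entry of the table. From now on $n\geq2$.

\smallskip\noindent\emph{Exterior powers.}
Here $M=\bigwedge^kU$ for a graded space $U$ of dimension $m$. As $\dim M_0=1$, we can index the grading so that $\dim U_{\leq0}=k$. The blocks are the spaces $\Hom(U_j,U_{j+1})$, and $S_1$ projects bijectively onto $M_1=\Hom(U_0,U_1)$.

Suppose that $\dim U_0\geq2$. Let $x,x'\in S_1$ project to maps $\alpha\otimes u$ and $\alpha'\otimes u'$ with $\alpha,\alpha'$ independent. Apply $xx'=x'x$ to a vector on which $\alpha=1$ and $\alpha'=0$. We get $x'u=0$. Since $u$ is arbitrary and such $x'$ span $S_1$, the space $S_1$ kills $U_1$. By \eqref{E:blocks}, $U_{\geq2}=0$, and so $\dim U_1=m-k\geq2$.

Dually, $\dim U_1\geq2$ implies $U_{<0}=0$ and $\dim U_0=k\geq2$. Since $n\geq2$, one of the two hypotheses holds, and hence both do. Then $\sigma=\min(k,m-k)<k(m-k)=n$, which is impossible.

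\smallskip
In the next three cases $\g=\mathfrak{so}(U)=\bigwedge^2U$. The space $U$ is graded by integers or by half-integers, and $U_{-j}$ is dual to $U_j$. We realize the spin representation on the exterior algebra of a graded maximal isotropic subspace containing $U_{>0}$.

\smallskip\noindent\emph{Odd orthogonal algebras.}
The grading is integral, and $\dim M_0=1$ forces $U_0$ to be a line $\CC e$. The space $S_1$ projects bijectively onto the block $U_1\wedge e$. If $x$ and $x'$ project to $u\wedge e$ and $u'\wedge e$, the component of $[x,x']$ in $\bigwedge^2U_1$ is a nonzero multiple of $u\wedge u'$. Thus $n=\dim U_1=1$, a contradiction.

\smallskip\noindent\emph{Even orthogonal algebras with half-integral grading.}
By \eqref{E:blocks}, the space $W=U_{1/2}$ has dimension at least two. Since $\dim M_0=1$, we have $M=\bigwedge^{\mathrm{even}}U_{>0}$ and $M_1=\bigwedge^2W$. As $n\geq2$, in fact $\dim W\geq3$.

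For $\omega\in\bigwedge^2W$, let $\theta_\omega\in\Hom(W,U_{3/2})$ be induced by the element of $S_1$ that projects to $\omega$. Commutativity on $U_{-1/2}=W^\vee$ reads
\[
\theta_\omega(\iota_\alpha\omega')=\theta_{\omega'}(\iota_\alpha\omega)\qquad\text{for all }\alpha\in W^\vee .
\]
Take $\omega=u_1\wedge u_2$ and $\omega'=u_1\wedge u_3$, where $u_1,u_2,u_3$ are part of a basis. The choice $\alpha=u_3^\vee$ gives $\theta_{u_1\wedge u_2}(u_1)=0$. So the trilinear map $\theta_{u_1\wedge u_2}(u_3)$ is alternating. The choice $\alpha=u_1^\vee$ shows that it is symmetric in $u_2$ and $u_3$. Hence $\theta=0$, and \eqref{E:blocks} gives $W=U_{>0}$. Then $\sigma=\lfloor m/2\rfloor<\binom m2=n$, which is impossible.

\smallskip\noindent\emph{Even orthogonal algebras with integral grading.}
By \eqref{E:blocks} we have $U_0\neq0$, and $\dim M_0=1$ forces $\dim U_0=2$. Let $e_+,e_-$ be an isotropic basis of $U_0$. The spaces $U_1\wedge e_\pm$ are blocks, and $S_1$ projects bijectively onto one of them, say $U_1\wedge e_+$. So the projection of $S_1$ to $U_1\wedge U_0$ consists of the elements $u\wedge e_++\theta(u)\wedge e_-$, where $\theta\in\End U_1$. By \eqref{E:blocks}, $\theta\neq0$.

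The components of commutators in $\bigwedge^2U_1$ give $u\wedge\theta(u')=u'\wedge\theta(u)$. If $n=\dim U_1\geq3$, wedging with $u$ shows that $\theta(u)\in\CC u$ for all $u$. Then $\theta$ is a scalar, and the relation forces $\theta=0$. Hence $n=2$.

Now $d^2=2^{m-1}$, so $d=2^r$ and $m=2r+1$. If $h_1,\dots,h_{m-1}$ are the positive degrees of $U$, counted with multiplicity, then \eqref{E:hilbert} gives
\[
\prod_i(1+t^{h_i})=\prod_{j=0}^{r-1}(1+t^{2^j})^2 .
\]
Comparing lowest terms and cancelling, we find that the $h_i$ are $1,1,2,2,\dots,2^{r-1},2^{r-1}$. By \eqref{E:blocks} these degrees have no gaps, so $r\leq2$. Since $m\geq5$, we get $m=5$ and $d=4$, and $\dim U_j=2$ for $|j|\leq2$.

It remains to find $F$ in this case. A graded Artinian quotient of $\CC[x_1,x_2]$ has the strong Lefschetz property \cite[Proposition 4.4]{HMNW}. So for a general linear form $x$, the operators $x$ and $2h-\sigma$ are part of an $\mathfrak{sl}_2$-triple in $\End M$. Applying $\pi$ to the third member gives such a triple in $\g$. It follows that $U=U_{-2}\otimes\CC[x]/(x^5)$. A second, independent linear form $x'$ acts on $U$ as $T\otimes x$ for some $T\in\End U_{-2}$.

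Suppose that $T$ has a single eigenvalue $\lambda$. Then $x'-\lambda x$ has square zero on $U$. Such an element of $\mathfrak{so}_{10}$ is conjugate to a sum of at most two commuting root vectors, each of which has square zero on $M$. Thus $(x'-\lambda x)^3\in J_F$, which is impossible because $d=4$.

So $T$ has two eigenvalues $\lambda_1,\lambda_2$. Each $x_i:=x'-\lambda_ix$ has Jordan type $(5,1^5)$ on $U$. The highest weight of the corresponding $\mathfrak{sl}_2$ on $M$ is $(4+2)/2=3$, so $x_i^4\in J_F$. Hence $J_F=(x_1^4,x_2^4)$, and $\partial_1\partial_2F\in\CC x_1^3\cap\CC x_2^3=0$. After scaling, $F=x_1^5+x_2^5$.

\smallskip\noindent\emph{Exceptional algebras.}
The number $56$ is not of the form $d^n$ with $n\geq2$. For $E_6$ we must have $n=d=3$. Number the simple roots as in \cite{Bourbaki}. From one end of the weight diagram, the first steps are $\alpha_1,\alpha_3,\alpha_4$, followed by $\alpha_2$ or $\alpha_5$. The first two graded pieces have dimensions $1$ and $3$, so $\alpha_3$ and $\alpha_4$ have degree $0$ and $\alpha_5$ has degree $1$. From the other end the first steps are $\alpha_6,\alpha_5,\alpha_4$, and the same count gives $\alpha_5$ degree $0$. This is a contradiction.
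\end{proof}

\section{Pentagonal quintics}\label{S:pentagon}

\begin{theorem}\label{T:pentagon}
The group $G'_f$ is $\Spin_{10}$ in a half-spin representation if and only if $f$ is pentagonal.
\end{theorem}

\begin{proof}[Proof of sufficiency]
Let $P=P_{a,b,c}$ with $c\neq0$. Up to scalars, $x_1$ and $x_2$ are the only linear forms whose fourth powers lie in $J_F$. Since $\partial_1\partial_2P\neq0$, the polynomial $P$ is not a direct sum. No translation removes the term $x_1^2x_2^2$, so $P$ is not antisymmetric. By Theorem \ref{T:groups} it remains to exclude $\SL_{16}$. We do this by showing that $\Sym^2\E_P$ is reducible.

Identify $\E_P\otimes_\CC\E_P$ with $\CC[w,\xi]$, the two sets of variables being $w+\xi$ and $w-\xi$. Put $\Phi=P(w+\xi)+P(w-\xi)$. The operators
\[
\delta_i=y_i\otimes1-1\otimes y_i=\frac{\partial}{\partial\xi_i}+\frac{\partial\Phi}{\partial\xi_i},\qquad i=1,2,
\]
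form a regular sequence on this free $R\otimes R$-module. The quotient by their images is $\E_P\otimes_R\E_P$, and $\nabla_i$ acts on it as $-2w_i$. The symmetric square is the image of the polynomials that are even in $\xi$.

The $\CC[w]$-torsion of $\Sym^2\E_P$ is a subconnection, because $g(w)u=0$ implies $g(w)^2y_iu=0$. We show that it is proper and nonzero. Writing $P_{ij}=(\partial_i\partial_jP)(w)$, we have
\[
\Phi=2P(w)+P_{11}\xi_1^2+2P_{12}\xi_1\xi_2+P_{22}\xi_2^2+10\bigl(w_1\xi_1^4+c\,\xi_1^2\xi_2^2+w_2\xi_2^4\bigr).
\]

For a general value of $w$, this is a Deligne polynomial of degree four in $\xi$. By Lemma \ref{L:basic}(1), $1$ is then not in $\delta_1\CC[\xi]+\delta_2\CC[\xi]$. So the class of $1$ is not torsion.

Next put $D=4w_1w_2-c^2$, $A=w_1^2+3a$ and $B=w_2^2+3b$. Then
\[
P_{11}=20w_1A+10cB,\qquad P_{22}=20w_2B+10cA,\qquad P_{12}=5cD,
\]
and $cP_{22}\equiv2w_2P_{11}\pmod D$. Therefore
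\[
\Phi\equiv2P(w)+P_{11}Q+10w_1Q^2\pmod D,\qquad\text{where } Q=\xi_1^2+\frac{2w_2}{c}\,\xi_2^2 .
\]
With $Q_i=\partial Q/\partial\xi_i$, it follows that $\delta_1Q_2-\delta_2Q_1=D\theta$ for a polynomial $\theta$ that is even in $\xi$. The class of $\theta$ is killed by $D$.

Suppose that this class is zero, say $\theta=\delta_1p_2-\delta_2p_1$. Then $\delta_1(Q_2-Dp_2)=\delta_2(Q_1-Dp_1)$. By regularity, $Q_1-Dp_1=\delta_1g$ for some $g$. Specializing $w$ to a point where $D=0$ gives $2\xi_1=\delta_1g$. This is impossible, since $\delta_1$ raises the degree in $\xi$ of a nonzero polynomial by exactly three.
\end{proof}

\begin{proof}[Proof of necessity]
By Theorems \ref{T:direct-sum} and \ref{T:groups} we may assume that $F=x_1^5+x_2^5$. For $\eta\in\Omega$, the set $Z_\eta=\{5z_i^4=\eta_i\}$ is a torsor under the group $\Gamma$ of pairs of fourth roots of unity. We claim that
\begin{equation}\label{E:Lambda}
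\Lambda_\eta=\langle1,\ x_1,\ x_1^3,\ x_2,\ x_2^3,\ x_1^2x_2^2\rangle .
\end{equation}

The space $\Lambda_\eta$ has dimension six. It is spanned by $\QQ$-valued functions on $Z_\eta$, namely the coroots and $1$. It is the image of $\CC[Z_\eta]$ under $\overline\pi(\eta)$, so it varies continuously with $\eta$. Being rational, it is locally constant. Hence it is stable under the monodromy group $\Gamma$.

Thus $\Lambda_\eta$ is the sum of the eigenlines of six characters of $\Gamma$, and this set of characters is stable under complex conjugation. Since $1,x_1,x_2\in\Lambda_\eta$, the first five functions in \eqref{E:Lambda} belong to $\Lambda_\eta$. The sixth eigenline is spanned by $x_1^2$, $x_2^2$ or $x_1^2x_2^2$.

By \eqref{E:inner}, $16(\lambda_z,\lambda_{z'})$ is the sum of the six characters at $z'/z$. Two half-spin weights $(\pm\frac12,\dots,\pm\frac12)$ differ in $0$, $2$ or $4$ signs, so this number is $6$, $2$ or $-2$. If $x_1^2\in\Lambda_\eta$, the sum at $(1,\sqrt{-1})$ would be $4$. The same argument excludes $x_2^2$, and \eqref{E:Lambda} follows.

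Call a polynomial with leading form $F$ \emph{admissible} if its functions $\varphi_2,\varphi_3,\varphi_4$ from \eqref{E:phi} lie in the space \eqref{E:Lambda}. By Proposition \ref{P:minuscule}, every polynomial with leading form $F$ and group $\Spin_{10}$ is admissible. In particular, $P_{a,b,c}$ is admissible for $c\neq0$. So is $P_{a,b,0}$, whose critical value is an odd series in $tz_1$ plus an odd series in $tz_2$.

Translate $f$ so that it has no terms $x_1^4$ and $x_2^4$. Choose $a,b,c$ so that $f-P_{a,b,c}$ has no terms $x_1^3$, $x_2^3$ and $x_1^2x_2^2$. Suppose that this difference has degree $k\in\{2,3,4\}$, with leading form $g$. The phases $\Psi(\xi,1/t)$ of the two polynomials differ by $t^{k-5}g(\xi)+O(t^{k-6})$. Hence their functions $\varphi_k$ differ by $g|_{Z_\eta}$, which therefore lies in \eqref{E:Lambda}.

By our choices, however, the monomials of $g$ belong to distinct characters of $\Gamma$, none of which occurs in \eqref{E:Lambda}. This contradiction shows that $f-P_{a,b,c}$ has degree at most one. Finally $c\neq0$, because $f$ is not a direct sum.
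\end{proof}

This completes the proof of Theorem \ref{TA}.

\section{Moments and exponential sums}\label{S:finite}

Fix a prime $\ell$ and an isomorphism $\overline\QQ_\ell\simeq\CC$. Let $f$ be a Deligne polynomial of degree $d+1$ over a finite field $\FF_q$ of characteristic $p>\max(\ell,d+1)$, and let $\psi$ be a non-trivial additive character. Put
\[
\cF_f=R^n\mathrm{pr}_{y\,!}\,\cL_{\psi(f(x)-y\cdot x)} .
\]
We recall the following results of Deligne \cite[\S8]{WeilI}, \cite[\S3.7]{WeilII}. The sheaf $\cF_f$ is lisse on $\Aff^n$, of rank $\mu$ and pure of weight $n$, and the other direct images vanish. Its trace function is $(-1)^nq^{n/2}S_f(y)$. Cup product and the substitution $x\mapsto-x$ identify its dual geometrically with $\cF_{f^-}$.

As the Fourier transform of a sheaf of rank one, $\cF_f$ is geometrically irreducible. Let $G$ be its geometric monodromy group. By purity, the identity component $G^\circ$ is semisimple \cite[1.3.9, 3.4.1]{WeilII}.

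\begin{theorem}\label{T:finite}
There is a number $p_0$, depending only on $n$, $d$ and the fixed prime $\ell$, with the following property. If $p>p_0$, then $G$ is the product of $G^\circ$ and a finite group of scalars, and $G^\circ$ is the group prescribed by Theorem \ref{TA}. Here the conditions on $f$ are understood over $\overline\FF_q$.
\end{theorem}

For a reductive group $H\subset\GL(V)$, let $m_j(H)$ be the dimension of the invariants in $V^{\otimes j}\otimes(V^\vee)^{\otimes j}$. We express these numbers by one formula in all characteristics.

For a polynomial $\Phi\colon\Aff^\nu\to\Aff^1$ over an algebraically closed field, put $\cG^i=R^i\Phi_!\QQ_\ell$ and
\[
\beta_i(\Phi)=h^0_c(\cG^i)+h^0_c(\cG^{i-1})+\rk\cG^{i-1}-\chi_c(\cG^{i-1}),
\]
where cohomology is taken on $\Aff^1$ and $\rk$ is the generic rank. Let $f_1,\dots,f_{2j}$ consist of $j$ copies of $f$ and $j$ copies of $f^-$. Let $\Phi_j$ be the restriction of $\sum_af_a(x^{(a)})$ to the linear space $\{\sum_ax^{(a)}=0\}$, which has dimension $\nu=(2j-1)n$.

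\begin{lemma}\label{L:moments}
\begin{enumerate}
\item Over $\CC$ we have $m_j(G_f')=\beta_{2jn}(\Phi_j)$. This is also the reduced Betti number in degree $(2j-2)n-1$ of a general fiber of $\Phi_j$.
\item Over $\FF_q$ we have $m_j(G)=\beta_{2jn}(\Phi_j)$, provided that the sheaves $\cG^i$ of $\Phi_j$ are tame at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $\E_{f_1}\otimes_\CC\dots\otimes_\CC\E_{f_{2j}}$, the $\nu$ operators $y_i^{(a)}-y_i^{(2j)}$ and the $n$ operators $\sum_ax_i^{(a)}$ all commute. Each of the two collections is a regular sequence. We compute the cohomology of the joint Koszul complex in degree $\nu$ in two ways.

Dividing by the first collection identifies it with the horizontal sections of $\E_f^{\otimes j}\otimes(\E_f^\vee)^{\otimes j}$. Dividing by the second identifies it with the cohomology in degree $\nu-n$ of the complex of polynomial forms on $\Aff^\nu$ with differential $\mathrm d+\mathrm d\Phi_j\wedge$. For any polynomial, the cohomology of this complex in degree $k$ is the reduced cohomology of a general fiber in degree $k-1$, by Dimca and Saito \cite{DS}. This proves the second assertion.

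Let $\Pi\subset\CC$ be a closed half-plane whose interior contains all atypical values of $\Phi_j$. The group just obtained is $H^{\nu-n}\bigl(\CC^\nu,\CC^\nu\setminus\Phi_j^{-1}\Pi\bigr)$. It is dual to $H_c^{2jn}(\Phi_j^{-1}\Pi)$. For each sheaf $\cG=\cG^i$ we have
\[
h^0_c(\Pi,\cG)=h^0_c(\cG),\qquad h^2_c(\Pi,\cG)=0,\qquad\chi_c(\Pi,\cG)=\chi_c(\cG)-\rk\cG .
\]
The Leray spectral sequence has only two columns, and gives the dimension $\beta_{2jn}(\Phi_j)$.

(2) The number $m_j(G)$ is the dimension of $H^{2n}_c\bigl(\Aff^n,\bigotimes_a\cF_{f_a}\bigr)$. By the K\"unneth formula and integration over $y$, this group is $H_c^{2jn}(\Aff^\nu,\cL_{\psi(\Phi_j)})$, up to a twist. If $\cG$ is tame at infinity, then all slopes of $\cG\otimes\cL_\psi$ at infinity equal $1$. With the Grothendieck--Ogg--Shafarevich formula, this gives
\[
h^0_c(\cG\otimes\cL_\psi)=h^0_c(\cG),\qquad h^2_c(\cG\otimes\cL_\psi)=0,\qquad\chi_c(\cG\otimes\cL_\psi)=\chi_c(\cG)-\rk\cG .
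\]
We conclude by the Leray spectral sequence as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finite}]
\emph{Step 1: the components of $G$.} The geometric fundamental group of $\Aff^n$ has no non-trivial finite quotient of order prime to $p$. So $G$ has no proper closed normal subgroup of index less than $p$.

There are finitely many conjugacy classes of connected semisimple subgroups of $\GL_\mu$, and each has a finite outer automorphism group. Hence for large $p$ we have $G=G^\circ Z$, where $Z$ is the finite centralizer of $G^\circ$ in $G$. By Jordan's theorem, $Z$ has an abelian normal subgroup $Z'$ of index bounded in terms of $\mu$. For large $p$ we get $G=G^\circ Z'$. Then $Z'$ is central, so it consists of scalars. In particular $G^\circ$ is irreducible, and $m_j(G)=m_j(G^\circ)$.

\emph{Step 2: the dimension of $G$.} Let $H\subset\GL_\mu$ be connected and semisimple, with maximal compact subgroup $K$. Then $m_j(H)=\int_K|\tr|^{2j}$, so these numbers determine the distribution of $|\tr|$ on $K$. The set $\{|\tr|\geq\mu-\varepsilon\}$ has measure of order $\varepsilon^{\dim H/2}$ as $\varepsilon\to0$. Hence they determine $\dim H$. Since there are finitely many classes of such $H$, there is a $j_0\geq2$ such that $m_1(H),\dots,m_{j_0}(H)$ already determine $\dim H$.

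Deligne polynomials of degree $d+1$ in $n$ variables are parameterized by a scheme $\mathcal P$ of finite type over $\ZZ[1/(\ell\,(d+1)!)]$. By proper base change and constructibility, the functions $\beta_{2jn}(\Phi_j)$ are constructible on $\mathcal P$. For $j\leq j_0$, the tameness hypothesis of Lemma \ref{L:moments} holds outside finitely many characteristics. This follows from Noetherian induction and Abhyankar's lemma, applied to strata whose generic points have characteristic zero; see \cite[\S4.7]{KatzSE}.

By Chevalley's theorem, being a direct sum, being antisymmetric and being pentagonal are constructible conditions. Consider the points of $\mathcal P$ where $f$ is not a direct sum and $\beta_{2jn}(\Phi_j)\neq m_j(H)$ for some $j\leq j_0$, with $H$ the group prescribed by Theorem \ref{TA}. They form a constructible set. By Theorem \ref{TA} and Lemma \ref{L:moments}(1), this set has no point of characteristic zero. So it meets only finitely many characteristics.

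Thus, if $p$ is large and $f$ is not a direct sum, then $\dim G^\circ=\dim H$ and $m_2(G^\circ)=m_2(H)$.

\emph{Step 3: identification.} If $H=\SL_\mu$, equality of dimensions gives $G^\circ=H$.

Let $f$ be antisymmetric. A translation of $f$ twists $\cF_f$ by a character of finite order, so we may assume that $f$ is odd. The pairing $(u,v)\mapsto u\cup[-1]^*v$ on $\cF_f$ is then perfect and $(-1)^n$-symmetric. Hence $G^\circ\subset H$, and the two groups are equal.

Let $f$ be pentagonal. The tensor square of a half-spin representation has three constituents, of dimensions $10$, $120$ and $126$. So $m_2(G^\circ)=3$. A non-trivial tensor product of groups has $m_2\geq4$, so $G^\circ$ is almost simple. It has dimension $45$, hence type $D_5$, and its irreducible representation of dimension $16$ is half-spin.

Direct sums are treated by induction on $n$, as in the first paragraph of the proof of Theorem \ref{T:direct-sum}.
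\end{proof}

\begin{corollary}[Sato--Tate law]\label{C:sato-tate}
Let $p>p_0$, and suppose that $f$ is not a direct sum over $\overline\FF_q$. Let $K$ be a maximal compact subgroup of $G^\circ$. Then for every $j\geq1$,
\[
\frac1{q^n}\sum_{y\in\FF_q^n}|S_f(y)|^{2j}=\int_K|\tr k|^{2j}\,dk+O_{n,d,j}(q^{-1/2}).
\]
In the orthogonal case, $K$ may have to be replaced by the other component of the compact orthogonal group.
\end{corollary}

\begin{proof}
Apply the trace formula to the sheaf $\cF_f^{\otimes j}\otimes(\cF_f^\vee)^{\otimes j}$, which is pure of weight $0$. Its cohomology is that of $\cL_{\psi(\Phi_j)}$, up to a shift and a twist. The total dimension is therefore bounded in terms of $n$, $d$ and $j$ \cite{KatzBetti}. By \cite[3.3.1]{WeilII}, the degrees below $2n$ contribute only to the error term.

The main term is the trace of Frobenius on the coinvariants of $G^\circ$. Frobenius acts through the normalizer of $G^\circ$ in $\GL_\mu$. Up to scalars, which act trivially, this normalizer is $\mathrm O_\mu$ in the orthogonal case and $G^\circ$ otherwise. The trace of one of its elements on the coinvariants is the average of the character over the corresponding coset of $K$.
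\end{proof}

\begin{corollary}[Direct sums as a jump locus]\label{C:betti}
Let $f$ be a smooth complex form of degree at least $3$, written as a direct sum of $r\geq1$ forms that are not themselves direct sums. Then the hypersurface
\[
X_f=\{f(u)+f(v)-f(w)-f(u+v-w)=1\}\subset\CC^{3n}
\]
has $b_{2n-1}(X_f)=2^{r-s}3^s$, where $s$ is the number of summands that have odd degree and are not cubes of linear forms. In particular, $f$ is a direct sum if and only if $b_{2n-1}(X_f)\geq4$.
\end{corollary}

\begin{proof}
By homogeneity, $X_f$ is isomorphic to a general fiber of $\Phi_2$. So $b_{2n-1}(X_f)=m_2(G'_f)$ by Lemma \ref{L:moments}(1), and this number is multiplicative over the summands. Apply Theorem \ref{TA} to each summand. One of even degree has a special linear group, and a cube has group $\SL_2$. In both cases $m_2=2$. Any other summand has a symplectic group of degree at least $4$ or a special orthogonal group of degree at least $16$, and then $m_2=3$.
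\end{proof}

\begin{example}\label{X:intro}
Take $f=x_1^5+x_2^5+5x_1^2x_2^2+t\,x_1x_2$ with $t\in\ZZ$, as in the introduction. It is neither a direct sum nor antisymmetric. The proof of necessity in Theorem \ref{T:pentagon} shows that it is pentagonal only if it equals $P_{0,0,1}$, that is, only for $t=-5$. So $G'_f=\Spin_{10}$ for $t=-5$, and $G_f'=\SL_{16}$ otherwise. Consequently
\[
\lim_{p\to\infty}\frac1{p^2}\sum_{y\in\FF_p^2}|S_f(y)|^4=
\begin{cases}3&\text{if }t=-5,\\2&\text{if }t\neq-5.\end{cases}
\]
\end{example}

\begin{example}[Binary quartics and ternary cubics]
The quartic $x_1^4+x_2^4+t\,x_1^2x_2^2$, with $t\neq\pm2$, is a direct sum exactly for $t\in\{0,6,-6\}$; see \cite{Fed}. Its group $G'_f$ is $\SL_3\otimes\SL_3$ for these values and $\SL_9$ for all others.

A smooth ternary cubic is a direct sum exactly when it is equivalent to the Fermat cubic. In that case its group is $\SL_2\otimes\SL_2\otimes\SL_2$ and $b_5(X_f)=8$. Every other smooth ternary cubic has group $\Symp_8$ and $b_5(X_f)=3$.
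\end{example}

\end{document}
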